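\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\newtheorem*{theoA}{Theorem A}
\newtheorem*{theoB}{Theorem B}
\theoremstyle{definition}
\newtheorem{defin}[theo]{Definition}
\newtheorem{ass}[theo]{Assumptions}
\newtheorem{rem}[theo]{Remark}

\newcommand{\kx}{\mathcal X}
\newcommand{\ky}{\mathcal Y}
\newcommand{\kw}{\mathcal W}
\newcommand{\ku}{\mathcal U}
\newcommand{\ko}{\mathcal O}
\newcommand{\IC}{\mathbb C}
\newcommand{\IQ}{\mathbb Q}
\newcommand{\IZ}{\mathbb Z}
\newcommand{\sm}{\mathrm{sm}}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\spe}{sp}

\title{Stable degenerations of aspherical surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{14J29; 14J10, 14D06, 32Q55}

\begin{document}

\begin{abstract}
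We prove that every degeneration of aspherical surfaces in the moduli space of stable surfaces is toroidal. In particular, the limit has neither isolated singularities nor pinch points. If it is singular but has no degenerate cusps or quotients of them, then the general fibre is covered by a Kodaira fibration or by a product of curves.
\end{abstract}

\maketitle

\section*{Introduction}

Curves and abelian varieties degenerate in a very restricted way: after a base change a one-parameter family has a canonical model which is locally a monomial function on a toric variety. Nothing of the kind holds for the stable surfaces of Koll\'ar and Shepherd-Barron \cite{KSB}. A limit of surfaces of general type can have quotient singularities, elliptic singularities or pinch points, and it is usually hard to decide which of them occur on a given component of the moduli space.

The answer is known for several classes of surfaces built from curves. Van Opstall \cite{vO05,vO06} and Liu \cite{Liu} treated products of curves and their free quotients. Rollenske \cite{Rol} determined the limits of very simple Galois Kodaira fibrations and found only normal crossings and two kinds of degenerate cusps. Families of curves over curves in general are covered by the theory of Abramovich and Vistoli \cite{AV}; see also \cite{Pat}. In each case the limit is computed by degenerating the curves from which the surface was made.

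Kodaira fibrations and surfaces isogenous to a product are \emph{aspherical}, that is, their universal cover is contractible. The purpose of this paper is to show that this topological property alone is responsible for the shape of their degenerations. Aspherical surfaces are central in Catanese's topological approach to moduli \cite{Cat15,Cat17}. They include ball quotients and certain Kummer coverings of the plane \cite{Pan}, and no classification of them is known.

We call a degeneration \emph{toroidal} if, after a base change, the local index one covers of its total space are toric, with the central fibre as toric boundary (Definition \ref{deftor}).

\begin{theoA}
Let $\kx\to\Delta$ be a $\IQ$-Gorenstein smoothing of a stable surface $X_0$ whose general fibre $X$ is aspherical.
\begin{enumerate}
\item The family is toroidal. At every singular point of $X_0$ the index one cover is a normal crossing point or a degenerate cusp. In particular $X_0$ has no isolated singularities.
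\item The smooth locus of $X_0$ has the same topological Euler number as $X$.
\item For every connected component $V^\circ$ of the smooth locus, the image of $\pi_1(V^\circ)$ in $\pi_1(X)$ has second $L^2$-Betti number at least $e(V^\circ)>0$.
\end{enumerate}
\end{theoA}

There is no hypothesis on the monodromy, and the fundamental group is not assumed to be linear or residually finite. A Stein universal cover would not be enough, since an ample divisor in an abelian threefold can acquire a node.

Our second result goes in the opposite direction: the simplest degenerations allowed by Theorem A occur only for the surfaces we started from.

\begin{theoB}
In the situation of Theorem A assume that $X_0$ is singular and that none of its index one covers is a degenerate cusp. Then a finite \'etale cover of $X$ is a Kodaira fibration or a product of curves.
\end{theoB}

The proof of Theorem A compares two counts of the Euler number. In Section \ref{seclocal} we show that each singular point of $X_0$ makes a non-negative contribution to $e(X)$, which vanishes only if the family is toroidal there. The last step uses the characterisation of toric singularities by Moraga and Svaldi \cite{MS}. In Section \ref{secdeg} we bound $e(X)$ from above. Asphericity implies that the second $L^2$-homology of $X$ is spanned by the components of a semistable limit, and we estimate what each of them can contribute.

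The estimate rests on two criteria for the existence of a pencil, proved in Section \ref{secpencil}. The first is a version of a theorem of Gromov \cite{Gro89}; see also \cite{ABR,NR}. We need it for covers of open surfaces which are neither simply connected nor of bounded geometry, and we replace the usual cup product lemma by the Hodge index theorem. The second adapts the argument with three disjoint divisors of Totaro and Pereira \cite{Tot,Per} to infinite covers. Section \ref{secmod} contains the consequences for the moduli space and the proof of Theorem B.

\section{Preparations}

\subsection{Smoothings of stable surfaces}
We work over $\IC$ and refer to \cite{KSB,KM} for the classes of singularities that occur. Let $\Delta$ be a small disc with coordinate $t$ in a smooth algebraic curve. A \emph{smoothing} of a stable surface $X_0$ is the restriction $\kx\to\Delta$ of a flat projective family with central fibre $X_0$, such that the other fibres are smooth and $K_\kx$ is $\IQ$-Cartier and relatively ample. We write $X$ for a general fibre. The pair $(\kx,X_0)$ is log canonical, so $\kx$ has canonical, hence rational, singularities. These properties survive a finite base change, which we allow throughout.

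\begin{defin}\label{deftor}
The smoothing is \emph{toroidal} at $x\in X_0$ if, after a finite base change, the index one cover of $\kx$ at $x$ together with its central fibre is analytically isomorphic to a germ of a toric threefold together with its toric boundary.
\end{defin}

Let $M_x\subset X$ be the Milnor fibre at $x$. It is a connected Stein domain of dimension two. Hence it has no homology above degree $2$, and $\pi_1(\partial M_x)\to\pi_1(M_x)$ is surjective. At all but finitely many singular points of $X_0$ the family has the form $uv=t^k$, and $M_x$ is homotopy equivalent to a circle. Integrating the Euler number of the nearby cycles we get
\begin{equation}\label{euler}
e(X)=e(X_0^{\sm})+\sum_{x\in\Sing X_0}e(M_x),
\end{equation}
where only finitely many terms are non-zero.

\subsection{Semistable models}\label{ssmodel}
After a base change there is a projective birational morphism $p\colon\ky\to\kx$ such that $\ky$ is smooth and its central fibre $Y_0$ is a reduced simple normal crossing divisor \cite{KKMS}. For a component $V$ of $Y_0$ let $D_V\subset V$ be the union of the double curves and put $V^\circ=V\setminus D_V$. We call $V$ \emph{principal} if it is not $p$-exceptional.

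Start the construction from a log resolution of $(\kx,X_0)$ and of the ideal of $\Sing X_0$. Then $p$ is an isomorphism outside $\Sing X_0$, and it identifies the sets $V^\circ$, for $V$ principal, with the connected components of $X_0^\sm$. For such $V$ the divisor $K_V+D_V$ is big, so the logarithmic Miyaoka--Yau inequality \cite{Miy} gives
\begin{equation}\label{bmy}
e(V^\circ)>0\qquad(V\text{ principal}).
\end{equation}

We use the standard description of the nearby fibre \cite{Cle}. The manifold $X$ is glued from the real oriented blow-ups $\overline V$ of the components $V$ along $D_V$. In particular each $V^\circ$ is an open subset of $X$. The natural map $\spe\colon X\to Y_0$ has a circle as fibre over a general point of a double curve. This circle is, up to orientation, the meridian of the curve in both adjacent components. The fibre over a triple point is a $2$-torus. The three circles meeting there add up to zero in its fundamental group, and any two of them generate it.

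\subsection{$L^2$-Betti numbers}
Let $\pi$ be an infinite torsion-free group. If $Y$ is a space with a map to $B\pi$, we say that a connected subspace has \emph{trivial image} if its fundamental group maps trivially to $\pi$.

Let $\ku$ be the algebra of operators affiliated to the von Neumann algebra of $\pi$. Modules over $\ku$ have an additive dimension, and we put $\beta_i(Y)=\dim H_i(Y;\ku)$. For connected $Y$ this is the $L^2$-Betti number of the Galois cover whose group is the image of $\pi_1(Y)$ in $\pi$. We need the following facts \cite[Chapters 1, 6, 7, 8]{Lue}.
\begin{itemize}
\item[(L1)] If $Y$ has the homotopy type of a finite complex, then $\sum(-1)^i\beta_i(Y)=e(Y)$, and $\beta_i(Y)=0$ implies $H_i(Y;\ku)=0$. The number $\beta_0(Y)$ counts the components with trivial image.
\item[(L2)] A circle bundle whose fibre is non-trivial in $\pi$ has no homology or cohomology with coefficients in $\ku$. We call a space with this property \emph{$\ku$-acyclic}.
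\item[(L3)] All $L^2$-Betti numbers of an infinite amenable group vanish. If they vanish for a normal subgroup of a group $G$, they vanish for $G$.
\end{itemize}

\section{Smoothings with vanishing Euler number}\label{seclocal}

In this section the general fibre need not be aspherical.

\begin{prop}\label{local}
Let $\kx\to\Delta$ be a smoothing and $x$ a singular point of $X_0$. Then $\pi_1(M_x)$ is virtually solvable and $e(M_x)\geq0$. If $e(M_x)=0$, then the smoothing is toroidal at $x$, and the index one cover of $X_0$ is a normal crossing point or a degenerate cusp.
\end{prop}

\begin{proof}
The index one cover of $\kx$ is \'etale outside the central fibre, so it induces a finite unramified cover of $M=M_x$. Its central fibre is still singular, because a ball has no free action of a non-trivial finite group. We may therefore assume that $\kx$ is Gorenstein. By \cite[Theorem 4.21]{KSB} the point $x$ is then a rational double point, a simple elliptic point, a cusp, a normal crossing point, a pinch point or a degenerate cusp.

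In the first three cases $\partial M$ is the link, whose fundamental group is finite or solvable. In the other cases $\partial M$ arises from the link by replacing a neighbourhood of each singular circle with an annulus bundle over that circle. For a normal crossing point this gives a union of two solid tori. For a pinch point it gives the union of a solid torus and an interval bundle over the Klein bottle. The components of the normalisation of a degenerate cusp are cyclic quotient singularities, glued in a cycle along their two axes. So in this case $\partial M$ is a cycle of copies of $T^2\times[0,1]$, that is, a torus bundle over a circle. In all cases $\pi_1(M)$ is virtually solvable.

We replace $\kx$ by a Milnor neighbourhood of $x$, write $\kx^*=\kx\setminus X_0$, and choose a semistable model $\ky$, which retracts onto $p^{-1}(x)$. Since $R^1p_*\ko_\ky=0$, we have $H^1(\ky;\IQ)=0$, and a line bundle on $\ky$ is determined by its Chern class. By the Leray sequence $H^1(M;\IQ)$ injects into the space of sections of $R^1\spe_*\IQ$, so the monodromy acts trivially on it. Hence $b_1(\kx^*)=1+b_1(M)$. The exact sequence
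\begin{equation}\label{gysin}
0\to H^1(\kx^*;\IQ)\to\bigoplus_{V\subset Y_0}\IQ\,V\to H^2(\ky;\IQ)\to H^2(\kx^*;\IQ)
\end{equation}
now shows that \emph{the group of principal divisors on $\kx$ supported on $X_0$ has rank $1+b_1(M)$.}

If the germ $X_0$ is irreducible, it follows that $b_1(M)=0$ and $e(M)\geq1$. This settles the isolated singularities and the pinch point.

At a normal crossing point $\kx$ is given by $uv=g(z,t)$, and $e(M)$ is the number of zeros of $g(\cdot,t)$ near the origin. It vanishes only if $g$ is a unit times a power of $t$, which is the toric case.

Finally let $x$ be a degenerate cusp with $n$ components. Let $S$ be a circle around $x$ in a branch of the double curve. On a neighbourhood $\mathcal S$ of $S$ the family has the form $uv=t^k$, and $T=\{|u|=|v|\}\times S$ is a fibre of the torus bundle $\partial M$. A generator $\Omega$ of $\omega_{\kx/\Delta}$ has a residue along the branch with a simple pole at $x$. Thus $\int_T\Omega\neq0$ for small $t$, and $b_2(M)\geq1$.

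The kernel of $H^1(\partial M)\to H^1(T)$ is spanned by the class $\theta$ pulled back from the base circle. This class does not extend to $M$, because $\theta\cup\Omega\neq0$ on $\partial M$ while $H^3(M)=0$. So $H^1(M)\to H^1(T)$ is injective, and $e(M)=1-b_1(M)+b_2(M)\geq0$.

Assume $e(M)=0$. Then $T\subset M$ is an isomorphism on rational cohomology, and so is $\mathcal S\setminus X_0\subset\kx^*$. Every Weil divisor on $\kx$ is $\IQ$-Cartier on $\mathcal S$, and $H^2(\mathcal S;\IQ)=0$, so its class in $H^2(\kx^*;\IQ)$ vanishes. By \eqref{gysin} it is $\IQ$-linearly equivalent to a divisor supported on $X_0$. Since $b_1(M)=2$, the local class group has rank $n-3$.

We use the following theorem of Moraga and Svaldi \cite{MS}. If a log canonical germ of dimension $d$ has a reduced boundary with $n$ components and a class group of rank $\rho$, then $n\leq d+\rho$, and equality implies that the pair is formally toric. We apply it on an \'etale neighbourhood of $x$ on which the $n$ components are defined. The algebraic class group injects into the analytic one, so equality holds. As $x$ is a log canonical centre, $X_0$ is the whole toric boundary. By Artin approximation the formal isomorphism can be replaced by an analytic one.
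\end{proof}

\section{Two criteria for the existence of a pencil}\label{secpencil}

The components of a semistable limit will be of the following type.

\begin{ass}\label{assum}
Let $V$ be a smooth projective surface, $B\subset V$ a simple normal crossing divisor, possibly empty, and $U=V\setminus B$. Let $\pi_1(U)\to\pi$ be a homomorphism to a torsion-free group. We assume that its image $G$ is non-trivial and that every meridian of $B$ has non-trivial image. We denote the $G$-cover of $U$ by $\tilde U$.
\end{ass}

The real oriented blow-up $\hat U$ of $V$ along $B$ is a compact manifold with interior $U$. Its boundary consists of circle bundles glued along tori, so it is $\ku$-acyclic by (L2).

\begin{defin}
A \emph{null pencil} is a fibration $g\colon V'\to C$ with connected fibres, from a blow-up of $V$ to a curve, such that the part of a general fibre lying over $U$ has trivial image.
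\end{defin}

A null pencil exists as soon as $U$ contains uncountably many pairwise disjoint complete irreducible curves with trivial image. Indeed, infinitely many of them have the same homology class, and these are fibres of a morphism to a curve by \cite[Theorem 2.1]{Tot}.

\begin{lem}\label{null}
If there is a null pencil, then $H_2(U;\ku)\to H_2(B\pi;\ku)$ is zero.
\end{lem}

\begin{proof}
Let $U'\subset V'$ be the preimage of $U$. Over a Zariski open subset $C^\circ\subset C$ it is a fibre bundle, and there the homomorphism to $\pi$ factors through $\pi_1(C^\circ)$. If the fibre over a point $s\notin C^\circ$ meets $U'$, then a power of the loop around $s$ is trivial in $\pi$, and so is the loop itself. Thus $U'\to B\pi$ factors, up to homotopy, through the curve $C'=g(U')$. We have $H_2(C';\ku)=0$ because $G$ is infinite, and $H_2(U';\ku)\to H_2(U;\ku)$ is surjective.
\end{proof}

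Both criteria rely on the Hodge index theorem in the following form.

\begin{lem}\label{index}
Let $\alpha$ be a real closed square integrable $(1,1)$-form on a connected complete K\"ahler surface of infinite volume. Then $\int\alpha\wedge\alpha\leq0$. If equality holds, then $\int\alpha\wedge\alpha'=0$ for every closed square integrable $2$-form $\alpha'$.
\end{lem}

\begin{proof}
By $L^2$-Hodge theory on complete K\"ahler manifolds \cite{Gro91}, $\alpha$ is the sum of a harmonic $(1,1)$-form $h$ and an $L^2$-limit of differentials of compactly supported forms. So we may replace $\alpha$ by $h$ in the integrals. The trace of $h$ is a square integrable harmonic function, hence zero. Therefore $h$ is anti-self-dual and $\int h\wedge h=-\|h\|^2$.
\end{proof}

\subsection{Square integrable one-forms}

\begin{prop}\label{cdf}
In the situation of \ref{assum}, if $\beta_1(U)>0$ then there is a null pencil.
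\end{prop}

\begin{proof}
Let $c_1,c_2\in G$ be the two meridians at a node of $B$. There is at most one ratio of positive integers $m_1:m_2$ with $c_1^{m_1}c_2^{m_2}=1$. If there is one, we extract the corresponding divisor by blowing up nodes and add its open part to $U$. This part is a copy of $\IC^*$ with non-trivial image, so $\beta_1(U)$ does not change, by (L2). Hence we may assume that the loop around the puncture of any branch of a curve in $U$ which tends to a point of $B$ is non-trivial in $G$.

Fix a K\"ahler form $\omega_V$ on $V$ and a complete K\"ahler form $\omega_0\geq\omega_V$ on $U$. Since $\partial\hat U$ is $\ku$-acyclic, the map from the first reduced $L^2$-cohomology of $(\hat U,\partial\hat U)$ to that of $\hat U$ is non-zero. So $\tilde U$ carries a real closed square integrable $1$-form, supported over a compact subset of $U$, which is not an $L^2$-limit of exact forms. Let $\eta\neq0$ be the $(1,0)$-part of its harmonic projection with respect to $\omega_0$. It is closed, holomorphic and square integrable.

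We change the metric to make $\eta$ bounded. Put $\alpha=i\eta\wedge\bar\eta$. By the mean value inequality the series $\sum_{g\in G}g^*\alpha$ converges to a smooth closed semipositive form $\nu$ on $U$, and $\int_U\nu\wedge\omega_0<\infty$. By the Skoda--El Mir theorem \cite[III.2.3]{Dem}, $\nu$ extends to a closed positive current on $V$. Non-pluripolar products of such currents have finite mass \cite[Proposition 1.6]{BEGZ}, so $\int_U\nu\wedge\nu<\infty$. For the complete K\"ahler metric $\omega_0+\nu$ the form $\eta$ is therefore both bounded and square integrable. Hence $\alpha$ is square integrable. As $\alpha\wedge\alpha=0$, Lemma \ref{index} gives $\int\alpha\wedge g^*\alpha=0$, that is,
\[\eta\wedge g^*\eta=0\qquad\text{for all }g\in G.\]
Thus $\eta$ defines a foliation with isolated singularities which descends to $U$.

The translates $g^*\eta$ tend weakly to zero, so one of them is not a constant multiple of $\eta$. Then $h=g^*\eta/\eta$ is a non-constant meromorphic function on $\tilde U$ with $dh\wedge\eta=0$. Choose a small transversal disc $\tau\subset\tilde U$ on which $h$ is injective and $\eta$ has no zero. The leaves $\tilde L_s$ through the points $s\in\tau$ are distinct, and by Fubini's theorem
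\[\int_{s\in\tau}\Bigl(\int_{\tilde L_s}\omega_V\Bigr)\,\alpha\leq\int_{\tilde U}\alpha\wedge\omega_V<\infty.\]
So uncountably many leaves of $\tilde U$ have finite area. Such a leaf is a finite cover of a leaf $L\subset U$ of finite area. The image of $\pi_1(L)$ in $G$ is finite, hence trivial.

A leaf of finite area meets each flow box in finitely many plaques, so it is closed outside the singular points of the foliation. By the extension theorems of Remmert--Stein and Bishop \cite{Bis} its closure in $V$ is an algebraic curve. This curve misses $B$ by the first paragraph. Since $\eta$ has local primitives, only countably many of these curves contain a singular point of the foliation. The remaining ones are pairwise disjoint, and we obtain a null pencil.
\end{proof}

\subsection{Compact curves in the cover}

\begin{prop}\label{curves}
In the situation of \ref{assum} suppose that there is no null pencil. Let $D\supset B$ be a simple normal crossing divisor and $F=D\setminus B$. Then $H_2(F;\ku)\to H_2(U;\ku)$ is injective. Every connected component of $F$ with trivial image is complete and negative definite.
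\end{prop}

\begin{proof}
An irreducible component of $F$ with trivial image has no punctures, since the loop around a puncture is a meridian of $B$. These components form a basis of $H_2(F;\ku)$. Let $I$ be the set of their lifts to $\tilde U$. The group $G$ acts freely on $I$ with finitely many orbits, and the intersection matrix is a bounded operator $Q$ on $\ell^2(I)$. Applying Lemma \ref{index} to compactly supported Chern forms we see that $Q\leq0$. Both assertions follow once we know that $Q$ is injective.

Suppose that $Qv=0$ for a real vector $v\neq0$. We may assume that $v$ is supported on one connected component $I_0$ of the intersection graph. The off-diagonal entries of $Q$ are non-negative, so $\langle Q|v|,|v|\rangle\geq0$ and therefore $Q|v|=0$. It follows that $v$ vanishes nowhere on $I_0$. Hence the kernel of $Q$ on $\ell^2(I_0)$ is a line, spanned by a positive vector. This vector is fixed by the stabiliser of $I_0$, which must be finite and thus trivial. So $I_0$ is finite. We obtain a connected compact effective divisor $\Phi\subset\tilde U$ which has degree zero on each of its components and is disjoint from its translates.

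Let $\Phi_1,\Phi_2,\Phi_3$ be three translates, and let $\omega$ be a complete K\"ahler form on $\tilde U$. Choose a compactly supported function $\psi$ with logarithmic poles such that $dd^c\psi=[\Phi_1]-[\Phi_2]-\Theta$ with $\Theta$ smooth. We take $\omega$ to be $G$-invariant, so that $\int\Theta\wedge\omega=0$. We also have $\int\Theta\wedge\Theta=0$.

By the Poincar\'e inequality on a compact connected domain, the functional $\xi\mapsto\int\xi\,\Theta\wedge\omega$ on test functions is bounded by a multiple of $\|d\xi\|$. The Riesz representation theorem gives a smooth function $\varphi$ with $d\varphi\in L^2$ such that $\gamma=\Theta-dd^c\varphi$ is primitive. For a cut-off function $\chi$ equal to $1$ on the support of $\Theta$, integration by parts yields
\[\|\chi\gamma\|^2=-\int\chi^2\gamma\wedge\gamma=\int\chi^2dd^c\varphi\wedge\gamma\leq \mathrm{const}\cdot\sup|d\chi|\,\|d\varphi\|\,\|\chi\gamma\|.\]
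By completeness $\gamma=0$. Thus $u=\psi+\varphi$ is a non-constant pluriharmonic function on $\tilde U\setminus(\Phi_1\cup\Phi_2)$.

The function $u$ is constant on $\Phi_3$, so $d^cu$ has no periods on a regular neighbourhood of $\Phi_3$. There $u$ is, up to a constant, the real part of a holomorphic function $w\neq0$ vanishing on $\Phi_3$. Since $\Phi_3\cdot\operatorname{div}(w)=0$, no further component of $\operatorname{div}(w)$ meets $\Phi_3$. So $w$ is proper near $\Phi_3$. Its fibres project to uncountably many disjoint complete curves in $U$ with trivial image. This gives a null pencil, a contradiction.
\end{proof}

\section{Degenerations of aspherical surfaces}\label{secdeg}

From now on $\kx\to\Delta$ is a smoothing with aspherical general fibre $X$. The group $\pi=\pi_1(X)$ is infinite and torsion-free, and $X=B\pi$. We fix a semistable model as in Section \ref{ssmodel}.

\subsection{Distributing the $L^2$-homology}
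We call a double curve of $Y_0$ \emph{essential} if its circle is non-trivial in $\pi$. For a component $V$ let $B_V\subset D_V$ be the union of the essential curves, and put
\[U_V=V\setminus B_V,\qquad F_V=D_V\setminus B_V.\]
The homomorphism $\pi_1(V^\circ)\to\pi$ factors through $\pi_1(U_V)$. We denote its image by $G_V$. If $G_V\neq1$, we are in the situation of \ref{assum}. In any case we have a classifying map $U_V\to X$, and we set
\[\rho(V)=\dim\operatorname{im}\bigl(H_2(U_V;\ku)\to H_2(X;\ku)\bigr).\]
The classifying map factors through $BG_V$, so
\begin{equation}\label{rhoG}
\rho(V)\leq\beta_2(BG_V).
\end{equation}

\begin{prop}\label{span}
We have $e(X)\leq\sum_V\rho(V)$, the sum running over all components of $Y_0$.
\end{prop}

\begin{proof}
Let $q\colon X\to Z$ collapse the circles over the inessential double curves. Over a triple point either no circle, one circle or the whole torus is collapsed. The space $Z$ is a finite complex, and $q$ is an isomorphism on fundamental groups. Since $X$ is aspherical, there is a map $r\colon Z\to X$ such that $r\circ q$ is homotopic to the identity.

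Let $E\subset Z$ be the part lying over the essential curves. Up to homotopy, it is glued along tori from circle bundles over the open essential curves and from the fibres over their triple points. Each of these spaces is a circle bundle with non-trivial fibre, so $E$ is $\ku$-acyclic.

The map $\overline V\to Z$ factors through a map of pairs $\iota_V\colon(\hat U_V,\partial\hat U_V)\to(Z,E)$. Comparing the $4$-cells we find
\[q_*[X]=\sum_V\iota_{V*}[\hat U_V,\partial\hat U_V]\qquad\text{in }H_4(Z,E;\IZ).\]
Every $\xi\in H_2(X;\ku)$ has the form $y\cap[X]$ with $y\in H^2(X;\ku)$. The class $r^*y$ lifts to a class $y'\in H^2(Z,E;\ku)$, and
\[\xi=r_*q_*\xi=\sum_V(r\circ\iota_V)_*\bigl(\iota_V^*y'\cap[\hat U_V,\partial\hat U_V]\bigr).\]
So the images of the modules $H_2(U_V;\ku)$ span $H_2(X;\ku)$. Finally $e(X)\leq\beta_2(X)$ by (L1), because $\beta_0(X)=\beta_4(X)=0$.
\end{proof}

\begin{lem}\label{exc}
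We have $\rho(V)=0$ if $G_V=1$, if $V$ has a null pencil, or if $V$ is $p$-exceptional.
\end{lem}

\begin{proof}
The first two cases follow from \eqref{rhoG} and Lemma \ref{null}. Let $V$ be exceptional with $G_V\neq1$. If $p(V)$ is a point $x$, then $G_V$ lies in the image of $\pi_1(M_x)$. It is amenable by Proposition \ref{local}, and we conclude by \eqref{rhoG} and (L3).

If $p(V)$ is a curve, consider the Stein factorisation of $V\to p(V)$. The part of a general fibre lying in $V^\circ$ is contained in the Milnor fibre of a general normal crossing point. Its fundamental group therefore maps onto a cyclic normal subgroup of $G_V$. If this subgroup is trivial we have a null pencil, and otherwise we use (L3).
\end{proof}

Let us call $V$ \emph{good} if it is principal, $G_V\neq1$ and there is no null pencil on $V$.

\begin{lem}\label{goodbound}
If $V$ is good, then $\rho(V)\leq e(V^\circ)+\beta_0(F_V)-\beta_1(F_V)$.
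\end{lem}

\begin{proof}
We drop the index $V$. We have $\beta_0(U)=0$, and $\beta_1(U)=0$ by Proposition \ref{cdf}. Since $\partial\hat U$ is $\ku$-acyclic, Poincar\'e duality gives $\beta_3(U)=\beta_4(U)=0$. Hence
\[\beta_2(U)=e(U)=e(V^\circ)+e(F).\]
By Proposition \ref{curves} the module $H_2(F;\ku)$ is a submodule of $H_2(U;\ku)$. It is generated by curves with trivial image, on which the classifying map is null-homotopic. So $\rho(V)\leq e(V^\circ)+e(F)-\beta_2(F)$, which is the claim.
\end{proof}

\subsection{Excluding rational homology balls}
A connected component of $F_V$ makes a positive contribution to $\beta_0(F_V)-\beta_1(F_V)$ only if it has trivial image and vanishing first Betti number. This is what a Wahl singularity would produce. To exclude such components we use the integrality of the canonical class.

\begin{prop}\label{bubble}
If $V$ is good, then no connected component of $F_V$ with trivial image is a tree of rational curves.
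\end{prop}

\begin{proof}
Suppose that $F$ is such a component. By Proposition \ref{curves} it is a negative definite connected component of $D_V$. The boundary $\Sigma\subset V^\circ$ of a regular neighbourhood of $F$ is therefore a rational homology sphere, and it has trivial image.

\emph{Step 1: $\Sigma$ bounds a rational homology ball.} A lift of $\Sigma$ to the contractible universal cover $\tilde X$ bounds a compact domain $W$. Let $V^{\mathrm c}$ be the complement in $V$ of an open regular neighbourhood of $D_V$. Since $G_V$ is infinite, no component of the preimage of $V^{\mathrm c}$ in $\tilde X$ is compact, and none of them lies in $W$. Every lift of $\Sigma$ borders on such a component. So $W$ lies on the side of $F$ and contains no further lift of $\Sigma$. Its stabiliser is finite, hence trivial, and $W$ embeds in $X$.

The components of $Y_0$ whose open parts lie in $W$ form a connected projective surface $N$, which meets the other components exactly in $F\subset V$. The Mayer--Vietoris sequence in $\tilde X$ shows that $b_1(W)=b_2(W)=0$. Moreover $c_1(K_X)$ vanishes in $H^2(W;\IZ)$, because $W$ lifts to $\tilde X$.

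\emph{Step 2: the canonical class near $N$.} Let $\kw$ be a regular neighbourhood of $N$ in $\ky$. Then $\kw\setminus Y_0$ is homotopy equivalent to a bundle over the circle with fibre $W$. As $H^1(W;\IZ)=0$, its second integral cohomology injects into the finite group $H^2(W;\IZ)$. Let $V_0=V$ and let $V_1,\dots,V_m$ be the components of $N$. The exact sequence
\[\bigoplus_{j=0}^m\IZ\,V_j\to H^2(\kw;\IZ)\to H^2(\kw\setminus Y_0;\IZ)\]
shows that $H^2(N;\IQ)$ is spanned by Chern classes of line bundles. It also shows that $c_1(K_\kw)$ is the class of a divisor $A=\sum a_jV_j$ with $a_j\in\IZ$. Adding a multiple of $Y_0$ we arrange $a_0=0$.

We have $H^1(N;\IQ)=0$, since $\pi_1(W)$ surjects onto $\pi_1(N)$. For a projective normal crossing variety the maps $H^i(N;\IC)\to H^i(N,\ko_N)$ are surjective. Hence $H^1(N,\ko_N)=H^2(N,\ko_N)=0$, and $K_\ky|_N\cong\ko_N(A)$.

We claim that all $a_j$ are non-negative. Otherwise let $a<0$ be their minimum and let $N'\subset N$ be the union of the $V_j$ with $a_j=a$. By adjunction, and because $Y_0$ is principal,
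\[\omega_{N'}\cong\ko_{N'}(A+N')\cong\ko_{N'}\Bigl(\sum_{a_j>a}(a_j-a-1)V_j\Bigr).\]
This bundle has a non-zero section, so $H^2(N',\ko_{N'})\neq0$. But that group is a quotient of $H^2(N,\ko_N)=0$.

\emph{Step 3: $p(N)$ is a point.} Write $K_\ky=p^*K_\kx+\sum r_jV_j$ on $\kw$. Here $r_j\geq0$ is the log discrepancy of $V_j$ with respect to $(\kx,X_0)$, and $r_0=0$. On $N$ the nef divisor $p^*K_\kx$ is numerically equivalent to $\sum b_jV_j$ with $b_j=a_j-r_j$.

Suppose first that $r_j=0$ for some $j\geq1$. Then $b_j\geq0=b_0$, so the maximum $b$ of the $b_j$ is attained on a component of $N$. On any such component
\[p^*K_\kx\equiv-\sum_j(b-b_j)V_j\]
is both nef and the negative of an effective divisor, hence zero. So all neighbours of that component attain the maximum as well. As $N$ is connected, $p^*K_\kx$ is numerically trivial on $N$, and $p(N)$ is a point.

Now suppose that $r_j>0$ for all $j\geq1$. Then all components of $N$ are exceptional, so $N$ is a connected component of $p^{-1}(\Sing X_0)$ and equals $p^{-1}(p(N))$. The pair $(\kx,X_0)$ is purely log terminal near $p(N)$, so $X_0$ is normal there \cite[Proposition 5.51]{KM}. Again $p(N)$ is a point.

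\emph{Step 4.} In both cases $N$ is a connected component of $p^{-1}(\Sing X_0)$. Thus $x=p(N)$ is an isolated singular point of $X_0$ with Milnor fibre $W$, and $V$ is a resolution of it with exceptional curve $F$. A log canonical surface singularity which is not rational is simple elliptic or a cusp, so $x$ is rational. Since $c_1(K_V)$ vanishes on $\Sigma$, the divisor $K_V$ is numerically equivalent near $F$ to an integral divisor supported on $F$. By rationality $x$ is Gorenstein, so it is a rational double point. Its Milnor number is positive, which contradicts $b_2(W)=0$.
\end{proof}

\subsection{The structure of the degeneration}

\begin{proof}[Proof of Theorem A]
If $V$ is good, then by Proposition \ref{bubble} every connected component $F$ of $F_V$ satisfies $\beta_0(F)\leq\beta_1(F)$. Proposition \ref{span} and Lemmas \ref{exc} and \ref{goodbound} give
\[e(X)\leq\sum_{V\text{ good}}\rho(V)\leq\sum_{V\text{ good}}e(V^\circ).\]
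On the other hand \eqref{euler} reads
\[e(X)=\sum_{V\text{ principal}}e(V^\circ)+\sum_{x\in\Sing X_0}e(M_x).\]
The terms of the first sum are positive by \eqref{bmy}, and those of the second are non-negative by Proposition \ref{local}. We conclude that every principal component is good, that $e(M_x)=0$ for all singular points $x$, and that equality holds in all our estimates. This proves (2), and (1) follows from Proposition \ref{local}. Finally $\rho(V)=e(V^\circ)$ for principal $V$, which together with \eqref{rhoG} gives (3).
\end{proof}

We record one more consequence of the equality. For principal $V$ and every connected component $F$ of $F_V$,
\begin{equation}\label{parabolic}
\beta_0(F)=\beta_1(F).
\end{equation}

\section{The boundary of the moduli space}\label{secmod}

\subsection{Boundary points and their smoothings}
An aspherical projective surface contains no rational curves, and asphericity is preserved in smooth families. So the aspherical surfaces of general type have ample canonical bundle and form a union $\mathfrak M^{\mathrm{as}}$ of connected components of Gieseker's moduli space. Let $\overline{\mathfrak M}^{\mathrm{as}}$ be its closure in the moduli space of stable surfaces.

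\begin{cor}
Every surface $X_0$ in $\overline{\mathfrak M}^{\mathrm{as}}\setminus\mathfrak M^{\mathrm{as}}$ is non-normal, has only the singularities listed in Theorem A, and satisfies
\[K_{X_0}^2+e(X_0^\sm)=12\,\chi(\ko_{X_0}).\]
Moreover every smoothing of $X_0$ is toroidal, whether or not its general fibre is known to be aspherical.
\end{cor}

\begin{proof}
The surface $X_0$ is singular and has a smoothing with aspherical general fibre. The first assertions follow from Theorem A and Noether's formula, since $K^2$ and $\chi$ are constant in the family. By Noether's formula again, the general fibre of any other smoothing has Euler number $e(X_0^\sm)$. Now apply \eqref{euler} and Proposition \ref{local}.
\end{proof}

\subsection{Limits without degenerate cusps}
We use the following theorem of Gromov and Schoen \cite{GS}; see \cite{Py} for a detailed account. Suppose that the fundamental group of a compact K\"ahler manifold acts minimally and without a fixed end on a tree which is neither a point nor a line. Then the manifold has a fibration with connected fibres onto a hyperbolic orbifold curve, and the action factors through the orbifold fundamental group.

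\begin{proof}[Proof of Theorem B]
By Theorem A the family is, near each singular point of $X_0$, a quotient of $\{uv=t^k\}\times\IC$ by a cyclic group acting freely outside the central fibre. The hypersurfaces $|u|=|v|$ give, for each connected component $\Gamma$ of $\Sing X_0$, a closed Seifert fibred $3$-manifold $S_\Gamma\subset X$, possibly one-sided. The components of $X\setminus\bigcup S_\Gamma$ are homotopy equivalent to the sets $V^\circ$ with $V$ principal. Let $G_\Gamma\subset\pi$ be the image of $\pi_1(S_\Gamma)$ and let $c\in G_\Gamma$ be the class of a general fibre. It generates a normal subgroup of $G_\Gamma$.

We first show that $c\neq1$. Otherwise all meridians over $\Gamma$ are trivial, since they lie in cyclic groups containing $\langle c\rangle$ with finite index. So on a principal component $V$ there is a connected component $F$ of $F_V$ lying over $\Gamma$. It consists of a smooth curve of some genus $h$ with trees of rational curves attached. If $F$ had trivial image, \eqref{parabolic} would read $1=2h$. So its image is non-trivial, and \eqref{parabolic} gives $h=1$.

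Hence $G_\Gamma$ has a subgroup of index at most $2$ which is a quotient of $\IZ^2$. As it is torsion-free, $H_3(\tilde X/G_\Gamma;\IZ/2)=0$. The lift of $S_\Gamma$ to $\tilde X/G_\Gamma$ therefore bounds a compact domain. This domain contains a finite cover of a component of $X\setminus\bigcup S_\Gamma$. So some principal component has virtually abelian image in $\pi$, contradicting Theorem A(3) and (L3).

Now $\pi$ acts cocompactly on the tree dual to the preimage of $\bigcup S_\Gamma$ in $\tilde X$. The vertex groups are conjugates of the $G_V$ and have positive second $L^2$-Betti number. The edge groups have an infinite cyclic normal subgroup, so by (L3) they have infinite index in the vertex groups. Thus the action is minimal, it has no fixed end, and every vertex has infinite valence. After subdividing inverted edges we apply the theorem of Gromov and Schoen. We get a fibration $g\colon X\to C$ such that the kernel $\Lambda$ of $\pi\to\pi_1^{\mathrm{orb}}(C)$ is contained in $G_\Gamma$.

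If $\langle c\rangle\cap\Lambda$ were non-trivial, then by (L3) all $L^2$-Betti numbers of $\Lambda$ and of $\pi$ would vanish, whereas $e(X)>0$. So the normal subgroups $\langle c\rangle$ and $\Lambda$ of $G_\Gamma$ intersect trivially and commute. We replace $X$ by a finite \'etale cover and $c$ by a power, so that $C$ is an ordinary curve of genus at least $2$. It remains to prove that $g$ is smooth. It is then either a Kodaira fibration or a holomorphic fibre bundle, and such a bundle becomes a product after a finite \'etale base change.

The space $X_\Lambda=X\times_C\tilde C$ is a classifying space for $\Lambda$. The element $c$ centralises $\Lambda$, so it acts trivially on $H_2(X_\Lambda;\IQ)$. For a closed disc $K\subset\tilde C$ without critical values on its boundary let $X_K\subset X_\Lambda$ be its preimage. Up to homotopy, $X_K$ and $X_\Lambda$ are obtained by gluing tubular neighbourhoods $P$ of singular fibres along one smooth fibre $\Phi$, and $H_3(P,\Phi;\IQ)=0$. Consequently $b_3(X_K)=0$ and $H_2(X_K;\IQ)$ injects into $H_2(X_\Lambda;\IQ)$. For the same reason, the images belonging to two disjoint discs meet only in $\IQ[\Phi]$.

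Since $c^nK$ is disjoint from $K$ for large $n$, we get $b_2(X_K)=1$ and $e(X_K)\leq2$ for all $K$. But $e(X_K)$ is $e(\Phi)$ plus a positive integer for each singular fibre over $K$. If $g$ had a singular fibre, there would be infinitely many over $\tilde C$, and $e(X_K)$ would be unbounded.
\end{proof}

\begin{rem}
Two questions are left open. For a stable curve the vanishing cycles and the components of the smooth locus inject on fundamental groups. Does the same hold for the Milnor fibres and the sets $V^\circ$ in Theorem A? Secondly, Rollenske \cite{Rol} proves that very simple cyclic Kodaira fibrations and their limits form connected components of the moduli space of stable surfaces. Our results control the local structure of all smoothings of a boundary point, but not their homotopy type. Is every smoothing of a surface in $\overline{\mathfrak M}^{\mathrm{as}}$ aspherical?
\end{rem}

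\end{document}
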